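\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\calclayout

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\cF}{\mathcal F}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bn}{\mathbf n}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\colim}{colim}

\begin{document}

\title[Characters and free actions on products of spheres]{Fusion-stable characters and free actions on widely spaced products of spheres}
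\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k$, we determine the finite groups that act freely on finite complexes homotopy equivalent to $\bbS^{n_1}\times\dots\times\bbS^{n_k}$ with $n_1\ll\dots\ll n_k$ arbitrarily large and widely spaced. They are the groups whose $p$-subgroups can be eliminated, for each prime $p$, by a sequence of $k$ fusion-stable characters. If $k\geq 2$ and fewer than $k$ characters suffice at the prime $2$, in particular for groups of odd order, the same condition characterizes free smooth actions on products of $k$ standard spheres. As an application, for $p$ odd and $s\geq 2$, the group $\GL_3(p^s)$, which has rank $2s$, needs exactly $3s$ spheres in this range of dimensions.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

By a theorem of Swan \cite{swan}, the finite groups acting freely on a finite complex homotopy equivalent to a sphere are those of rank at most one. Here $\rk(G)$ is the maximum over all primes $p$ of $\rk_p(G)$, the largest $r$ with $(\bbZ/p)^r\leq G$. Madsen, Thomas and Wall \cite{mtw} showed that such a group acts freely and smoothly on a sphere unless Milnor's condition on involutions \cite{milnor} forbids it. Neither theorem prescribes the dimension, and both produce actions in arbitrarily large dimensions. \"Unl\"u and Yal\c c\i n \cite{uy} take the corresponding question for several spheres as their goal.

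\begin{problem}\label{prob:main}
Given $k$, which finite groups act freely on a product of $k$ spheres?
\end{problem}

Benson and Carlson \cite{bc} conjectured that, for actions on finite complexes, the answer is $\rk(G)\leq k$. The inequality $\rk_p(G)\leq k$ was shown to be necessary by Hanke \cite{hanke} when $p$ is large compared with the dimension, and recently by VandeBogert \cite{vdb} when $p=2$. Actions on $\rk(G)$ homotopy spheres were constructed for most groups of rank two by Adem and Smith \cite{as} and Jackson \cite{jackson}, and for $p$-groups of rank three, $p$ odd, by Klaus \cite{klaus}. Every finite group acts freely and homologically trivially on some homotopy product of spheres \cite{uy2}, and Davis \cite{davis} made these actions smooth by adding one sphere. See \cite{survey} for a recent survey.

These constructions add one sphere at a time, using compatible representations of the isotropy subgroups, and they allow each sphere to be arbitrarily large compared with the previous ones. There are groups for which the expected first step is impossible \cite{unlu, oy}. That is a limitation of a method, since an action on a product need not respect any projection. In this paper we prove that, when the dimensions are widely spaced, \emph{every} free action gives rise to such a sequence of representations. This answers Problem \ref{prob:main} in that range of dimensions, for all $G$ and all $k$.

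The answer uses a version of the reduction sequences of \cite[Section 4]{uy}, taken one prime at a time. A \emph{family} is a nonempty set of subgroups closed under conjugation and under taking subgroups.

\begin{definition}\label{def:length}
Let $\cF$ be a family of $p$-subgroups of $G$. An \emph{$\cF$-character} is a class function $\chi\colon G\to\bbQ$ with $\chi(1)>0$, some positive multiple of which restricts to the character of a complex representation on every $P\in\cF$. Put
$$\cF^{\chi}=\Big\{P\in\cF \ \Big|\ \sum_{g\in P}\chi(g)>0\Big\}.$$
This is the family of those $P\in \cF$ that fix a nonzero vector. A \emph{reduction sequence} of length $k$ at $p$ is a sequence $\chi_1,\dots,\chi_k$ such that, starting from the family $\cF_0$ of all $p$-subgroups, each $\chi_i$ is an $\cF_{i-1}$-character, $\cF_i=\cF_{i-1}^{\chi_i}$, and $\cF_k=\{1\}$. Let $\ell_p(G)$ be the least length of such a sequence, and let $\ell(G)=\max_p\ell_p(G)$.
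\end{definition}

The number $\ell_p(G)$ depends only on the fusion system of $G$ on a Sylow $p$-subgroup $S$, and it can be found by solving finitely many linear programs. It lies between $\rk_p(G)$ and $\log_p|S|$ (Lemma \ref{lem:bounds}).

Given a function $\Phi\colon\bbN\to\bbN$, call $\bbS^{n_1}\times\dots\times\bbS^{n_k}$ \emph{$\Phi$-spaced} if $n_1>\Phi(0)$ and $n_{i+1}>\Phi(n_i)$ for $1\le i<k$. Our main result is the following.

\begin{theorem}\label{thm:main}
For a finite group $G$ and an integer $k\geq1$, the following are equivalent.
\begin{enumerate}
\item $\ell(G)\leq k$.
\item For every $\Phi$, the group $G$ acts freely and homologically trivially on a finite complex homotopy equivalent to a $\Phi$-spaced product of $k$ spheres.
\item For every $\Phi$, the group $G$ acts freely on a finite dimensional complex homotopy equivalent to a $\Phi$-spaced product of $k$ spheres.
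\end{enumerate}
\end{theorem}

Actions on complexes are understood to be cellular. For $k=1$ we recover Swan's theorem. There is also a smooth version, with no additional sphere.

\begin{theorem}\label{thm:smooth}
Suppose that $k\geq2$ and $\ell_2(G)<k$. Then $\ell(G)\leq k$ if and only if, for every $\Phi$, the group $G$ acts freely, smoothly and homologically trivially on a $\Phi$-spaced product of $k$ standard spheres.
\end{theorem}

The hypothesis on $\ell_2$ is automatic for groups of odd order. For any nontrivial group, the least number of spheres in arbitrarily widely spaced free smooth actions is therefore $\ell(G)$ or $\ell(G)+1$. The second value occurs for the dihedral group of order six, by Milnor's theorem.

If all Sylow subgroups of $G$ are abelian, then $\ell_p(G)=\rk_p(G)$ for all $p$ (Lemma \ref{lem:bounds}), so $G$ acts freely on a homotopy product of $\rk(G)$ spheres. In general, the rank can be too small by a constant factor.

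\begin{theorem}\label{thm:GL3}
Let $p$ be odd and $s\geq2$. The group $\GL_3(p^s)$ has rank $2s$, and it acts freely and smoothly on a product of $3s$ spheres. There is a function $\Phi$ such that it has no free action on a finite dimensional complex homotopy equivalent to a $\Phi$-spaced product of fewer than $3s$ spheres.
\end{theorem}

Our results have two limitations. The function $\Phi$ comes from a compactness argument and is not explicit, and nothing is asserted about spheres of small or comparable dimensions. In particular, Theorem \ref{thm:GL3} does not by itself disprove the Benson--Carlson conjecture. Also, we do not decide whether smooth actions need the additional sphere when $\ell_2(G)=\ell(G)\geq2$.

Section \ref{sec:construction} contains the constructions. The implication (1)$\Rightarrow$(2) uses known fibre join methods; the new point there is the smoothing. The main part of the paper is Section \ref{sec:recover}, where we prove (3)$\Rightarrow$(1). Theorem \ref{thm:GL3} is proved in Section \ref{sec:linear}.

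\section{Constructions of free actions}\label{sec:construction}

In this section we prove (1)$\Rightarrow$(2) of Theorem \ref{thm:main} and the existence part of Theorem \ref{thm:smooth}. The use of fibre joins to remove obstructions comes from \cite{cp, as, klaus, uy2}, and the use of a base with prime power isotropy from \cite{hy}. We may assume $G\neq1$.

\subsection{Framed fibrations}
Let $B$ be a finite dimensional $G$-CW-complex whose isotropy subgroups have prime power order. Let $\chi=V^+-V^-$ be a virtual complex representation of $G$ of positive dimension which restricts to an actual representation of each isotropy subgroup. A $G$-fibration $\xi$ over $B$ has \emph{type $m\chi$} if its fibre over $b$ is $G_b$-homotopy equivalent to the unit sphere of $m\chi|_{G_b}$. A \emph{framing} of $\xi$ is a $G$-fibre homotopy equivalence
$$\xi * \bbS(mV^-)\simeq B\times\bbS(mV^+),$$
where $*$ is the fibre join. Fibre join powers of framed fibrations are framed. The total space of $\xi$ has the $G$-homotopy type of a finite dimensional $G$-CW-complex, built cell by cell over $B$ (see \cite{ilhan, uy2}). We always replace it by such a complex.

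\begin{lemma}\label{lem:extend}
Let $\xi$ be a framed fibration of type $m\chi$ over a possibly empty $G$-subcomplex $A\subseteq B$. Then some fibre join power of $\xi$ extends to a framed fibration over $B$.
\end{lemma}

\begin{proof}
Let $P$ have prime power order and let $U\neq 0$ be a complex representation of $P$. For fixed $j\geq 0$, the group $\pi_j\Aut_P(\bbS(mU))$ is finite for large $m$, where $\Aut_P$ denotes the monoid of equivariant self-equivalences (\cite[Proposition 2.5]{klaus}, \cite{uy2, libman}). The $t$-fold join of a class $\theta$ is a product of $t$ stabilizations of $\theta$. These agree, since permutations of the summands are isotopic to the identity through unitary $P$-maps. So the $t$-fold join kills the whole group when its order divides $t$.

Now extend $\xi$ over the skeleta of $(B,A)$. There is no obstruction on cells of dimension at most one, and the obstruction on a cell $G/P\times D^n$ with $n\geq2$ lies in $\pi_{n-2}\Aut_P(\bbS(m\chi|_P))$. Only finitely many $P$ and $n$ occur, so finitely many passages to join powers remove all obstructions. Then extend the framing in the same way. Its obstructions lie in the groups $\pi_{n-1}\Aut_P(\bbS(mV^+))$.
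\end{proof}

Applying the lemma to the trivial group and the cone on $B$, we see that a join power of a framed fibration is nonequivariantly trivial, together with its framing.

\subsection{Actions on finite complexes}\label{sub:finite}
Assume $\ell(G)\leq k$. For each prime $p$ dividing $|G|$, take a shortest reduction sequence and put copies of the constant function $1$ \emph{in front} of it, to get a sequence $\chi_{1,p},\dots,\chi_{k,p}$ with families $\cF_{i,p}$. We make two changes which do not affect these families. First, set $\chi_{i,p}(g)=0$ whenever $\langle g\rangle\notin\cF_{i-1,p}$. Second, if $p$ is odd, the members of $\cF_{k-1,p}$ have free representations and so are cyclic. We then replace $\chi_{k,p}$ by the function with value $p-1$ at the identity, $-1$ on elements of order $p$, and $0$ elsewhere.

Rescale so that $\chi_{i,p}(1)$ is independent of $p$. Let $\chi_i$ agree with $\chi_{i,p}$ on $p$-elements, for each $p$, and vanish on the other elements. It is rational valued and constant on the generators of each cyclic subgroup, so after another rescaling it is a virtual character of $G$. The extension by zero of a character of a subgroup of an abelian group is proportional to the induced character. Hence:
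\begin{itemize}
\item[$(*)$] On a cyclic subgroup $C\neq1$ of odd prime power order, every $\chi_i$ is the character of a representation, and that of $\chi_k$ has no nonzero $C$-fixed vector.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:main}, $(1)\Rightarrow(2)$]
There is a finite dimensional contractible $G$-CW-complex $Y_0$ with isotropy subgroups of prime power order \cite{ln}. Suppose that $Y_{i-1}$ has isotropy in $\bigcup_p\cF_{i-1,p}$. By Lemma \ref{lem:extend} there is a framed fibration $\xi_i\colon Y_i\to Y_{i-1}$ of type $V_i=m_i\chi_i$. Its total space has isotropy in $\bigcup_p\cF_{i,p}$. Passing to a join power, we make $\xi_i$ nonequivariantly trivial and make $n_i=\dim V_i-1$ as large as we like.

The complex $X=Y_k$ is free, and $X\simeq\bbS^{n_1}\times\dots\times\bbS^{n_k}$. The framings give $G$-invariant Thom classes. If $n_i>n_1+\dots+n_{i-1}$ for all $i$, the Gysin sequences show inductively that $G$ acts trivially on $H_*(X;\bbZ)$.

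The space $X/G$ is finitely dominated. In the derived category of $\bbZ G$, the complex $C_*(X)$ is the fibre of the cap product with the Euler class $e(\xi_k)$ on $C_*(Y_{k-1})$. Replacing $\xi_k$ by its $t$-fold join replaces $e(\xi_k)$ by $e(\xi_k)^t$. By the octahedral axiom, the new chain complex is an iterated extension of $t$ even shifts of the old one. So the finiteness obstruction is multiplied by $t$. Since $\widetilde K_0(\bbZ G)$ is finite, $X/G$ is homotopy equivalent to a finite complex for a suitable $t$.
\end{proof}

\subsection{Smooth actions}
Davis \cite{davis} removes the surgery obstruction by multiplying with a sphere, which bounds a disk. We show that, after restriction to a $2$-hyperelementary subgroup, the first sphere of $X$ can already be filled in without creating fixed points. Recall that $H$ is $2$-hyperelementary if it is an extension of a $2$-group by a normal cyclic subgroup of odd order. Besides the surgery exact sequence \cite{wall}, we use three standard facts, with trivial orientation character.
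\begin{itemize}
\item[(S1)] Restriction to the $2$-hyperelementary subgroups is injective on $L^h_d(\bbZ G)$. This follows from Dress induction \cite{dress}, as $L^h_d(\bbZ G)$ is finitely generated and has no odd torsion \cite{wall6}.
\item[(S2)] The cokernel of the transfer $L^h_d(\bbZ G)\to L_d(\bbZ)$ is a finite $2$-group. For $4\mid d$, this holds because the multisignature $L_d^h(\bbZ G)\to RO(G)$ is an isomorphism after inverting $2$ \cite{wall, wall6}.
\item[(S3)] If $(W,\partial W)$ is a finite Poincar\'e pair of dimension at least $6$, both spaces are connected, and $\pi_1\partial W\to\pi_1W$ is an isomorphism, then each smooth normal invariant is realized by a homotopy equivalence from a manifold pair, uniquely up to $h$-cobordism (the $\pi$-$\pi$ theorem \cite{wall}).
\end{itemize}

\begin{proposition}\label{prop:smooth}
If $k\geq2$, $\ell(G)\leq k$ and $\ell_2(G)<k$, then $X$ can be chosen, with any prescribed spacing, to be $G$-homotopy equivalent to a free smooth action on $\bbS^{n_1}\times\dots\times\bbS^{n_k}$.
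\end{proposition}

\begin{proof}
\emph{Free fillings.} Along with the $Y_i$ we construct, for each $2$-hyperelementary $H\leq G$, $H$-complexes $W^H_i\supseteq Y_i$. Let $W^H_1$ be the mapping cylinder of $Y_1\to Y_0$. Since $\ell_2(G)<k$, the sequence at $2$ starts with a constant function, so $\cF_{1,2}$ contains all $2$-subgroups. (If $|G|$ is odd, put $\cF_{i,2}=\{1\}$.) Thus each isotropy subgroup of $W^H_1$ is in $\cF_{1,2}$ or is cyclic of odd prime power order.

Suppose that the same holds for $W^H_{i-1}$ and $\cF_{i-1,2}$. By $(*)$, $\chi_i$ restricts to a character on all these isotropy subgroups. By Lemma \ref{lem:extend}, after passing to a join power, $\xi_i$ extends to a framed $H$-fibration $W^H_i\to W^H_{i-1}$ which is nonequivariantly trivial as a framed fibration. One power works for all $H$, and the induction continues.

Since $k\geq2$, the fibration $\xi_k$ is among those extended, so $W^H=W^H_k$ is a free $H$-complex by $(*)$. As before, a further join power at the last step makes $X/G$ and all $W^H/H$ finite up to homotopy. Nonequivariantly,
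\begin{equation}\label{eq:pair}
(W^H,X)\simeq(D^{n_1+1},\bbS^{n_1})\times\bbS^{n_2}\times\dots\times\bbS^{n_k}.
\end{equation}

\emph{A normal map.} We work in spectra with a $G$-action, where equivalences are the underlying ones, and write $S^V$ for the stable sphere of a virtual representation $V$. The framing identifies the Thom spectrum of $\xi_i$ with $(Y_{i-1})_+\wedge S^{V_i}$. The cofibre sequence defining the Thom space therefore gives a map $(Y_{i-1})_+\wedge S^{V_i}\to\Sigma(Y_i)_+$. As $Y_0$ is contractible, these compose to
$$c\colon S^V\longrightarrow\Sigma^\infty X_+,\qquad V=V_1+\dots+V_k-\bbR^k.$$
The same construction for pairs, starting from $W^H_1/Y_1\simeq S^{V_1}$, gives an $H$-map $c_H\colon S^{V+1}\to\Sigma^\infty W^H/X$ with boundary $c$. Under \eqref{eq:pair} these are nonequivariantly the usual Pontryagin--Thom classes, up to sign.

Because $X$ is finite and free, the norm map
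$$(X_+\wedge S^{-V})_{hG}\longrightarrow(X_+\wedge S^{-V})^{hG}$$
is an equivalence. So $c$ determines an element of $\pi_0$ of the Thom spectrum of $-V$ over $X/G$, whose transfer to $X$ is the underlying class of $c$. Its Hurewicz image is a fundamental class for the Poincar\'e complex $X/G$, of dimension $d=\sum n_i$. Transversality gives a smooth degree one normal map to $X/G$. Let $\sigma\in L^h_d(\bbZ G)$ be its surgery obstruction.

In the same way, $c_H$ gives a degree one normal map to the Poincar\'e pair $(W^H/H,X/H)$, whose boundary is the lift of our normal map to $X/H$. By (S3), $\sigma$ restricts to zero on $H$. By (S1), $\sigma=0$. We obtain a homotopy equivalence $M\to X/G$ from a closed smooth manifold.

\emph{The universal cover.} Let $S$ be a Sylow $2$-subgroup of $G$. By (S3), the normal invariant of $(W^S/S,X/S)$ is realized by a manifold pair $(N,M')$. Its universal cover has the normal invariant of the standard pair \eqref{eq:pair}. By uniqueness in (S3) and the $h$-cobordism theorem, $\widetilde M'$ is diffeomorphic to the standard product of spheres.

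The structures $M'$ and $\widetilde M/S$ on $X/S$ have the same normal invariant, so $M'$ is obtained from $\widetilde M/S$ by the action of some $\theta\in L^h_{d+1}(\bbZ S)$. Hence $\widetilde M'$ is obtained from $\widetilde M$ by the action of the transfer $\tr\theta\in L_{d+1}(\bbZ)$. The element induced from $\theta$ in $L^h_{d+1}(\bbZ G)$ has transfer $[G:S]\tr\theta$. Since $[G:S]$ is odd, (S2) shows that $\tr\theta=\tr\theta'$ for some $\theta'\in L^h_{d+1}(\bbZ G)$. Acting on $M$ by $\theta'$ gives a manifold homotopy equivalent to $X/G$ with universal cover diffeomorphic to $\widetilde M'$.
\end{proof}

\section{Recovering characters from an action}\label{sec:recover}

We now prove (3)$\Rightarrow$(1). Fix a prime $p$. Cohomology and cochains have coefficients in $\bbF_p$.

The idea is to let the dimension of the last sphere tend to infinity. In the limit we find an action on the $p$-completion of the product of the other spheres. The original spaces need not map equivariantly to this limit, so there is no spherical fibration to study. We show that its Thom module exists anyway, and that it defines a dimension function. For a single sphere, dimension functions of homotopy actions are due to Grodal and Smith \cite{gs} and Okay and Yal\c c\i n \cite{oy}. Our analysis of the Thom module, once it is constructed, follows the algebraic Smith theory of \cite{dw, lz}.

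\subsection{Towers and homotopy fixed points}
A space is \emph{$p$-finite} if it has finitely many components, each with finitely many nonzero homotopy groups, all of them finite $p$-groups. A \emph{$G$-tower} $T$ is a sequence $\dots\to T_1\to T_0$ of $p$-finite $G$-spaces, where equivariant maps that are weak equivalences are regarded as equivalences. For a $p$-subgroup $Q$, put
$$H^*(T)=\colim H^*(T_N),\qquad H^*_Q(T)=\colim H^*((T_N)_{hQ}),$$
and define the cochains $C^*(T)$ similarly. We call $T$ \emph{connected} if $H^0(T)=\bbF_p$. The spaces $T_N^{hQ}$ are $p$-finite and form an $N_G(Q)/Q$-tower $T^{hQ}$. If $K\trianglelefteq Q$, then $(T^{hK})^{h(Q/K)}\simeq T^{hQ}$.

For an elementary abelian $p$-group $C$, Lannes' functor $\Fix_C$, from unstable $H^*C$-modules to unstable modules, is left adjoint to $H^*C\otimes-$. We need the following properties.
\begin{itemize}
\item[(F1)] $\Fix_C$ is exact and commutes with colimits, suspensions and tensor products (over $H^*C$ in the source). It takes unstable algebras to unstable algebras \cite[Section 4]{lannes}.
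\item[(F2)] If $M$ is finitely generated over $H^*C$, the unit $M\to H^*C\otimes\Fix_CM$ becomes an isomorphism after inverting the nonzero linear forms \cite{dw, lz}. A linear form means an element of $H^1C$ if $p=2$, and of $\beta H^1C$ if $p$ is odd.
\item[(F3)] $H^*(T^{hC})\cong\Fix_CH^*_C(T)$, naturally in the $C$-tower $T$. This is Lannes' theorem for $p$-finite spaces \cite{lannes, morel}, followed by a colimit.
\end{itemize}
By (F2), (F3) and induction, if $H^*(T)$ is finite dimensional, then so is $H^*(T^{hQ})$ for every $p$-subgroup $Q$.

\subsection{Spherical sequences}
Fix a nonprincipal ultrafilter on the indices $\alpha\in\bbN$. Limits, boundedness and the words ``almost all'' refer to this ultrafilter.

Let $T$ be a connected $G$-tower with $H^*(T)$ finite dimensional. A sequence of $G$-towers $(Z_\alpha)$ \emph{lies over} $T$ if we are given integers $N_\alpha\to\infty$ and $G$-maps $(Z_\alpha)_{N_\alpha}\to T_{N_\alpha}$. Lifting a basis of $H^*(T)$ to some $H^*(T_N)$ gives ring homomorphisms $H^*(T)\to H^*(Z_\alpha)$ for almost all $\alpha$. Any two choices agree for almost all $\alpha$. Note that $(Z_\alpha^{hQ})$ then lies over $T^{hQ}$, whenever the latter is connected.

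\begin{definition}
The sequence $(Z_\alpha)$ is \emph{spherical} over $T$, of dimension $(d_\alpha)$, if $d_\alpha\to\infty$ and, for almost all $\alpha$, the $H^*(T)$-module $H^*(Z_\alpha)$ is free on $1$ and a class of degree $d_\alpha-1$.
\end{definition}

\begin{proposition}\label{prop:key}
Let $E$ be an elementary abelian $p$-group, and let $(Z_\alpha)$ be a spherical sequence of $E$-towers over $T$, of dimension $(d_\alpha)$. Suppose that $T^{hC}$ is connected for all $C\leq E$. Then there are real representations $W_\alpha$ of $E$, of dimension $d_\alpha$, such that for each $C\leq E$:
\begin{enumerate}
\item if $\dim W_\alpha^C\to\infty$, then $(Z_\alpha^{hC})$ is spherical over $T^{hC}$, of dimension $(\dim W_\alpha^C)$;
\item if $\dim W^C_\alpha$ is bounded, then $H^*(Z_\alpha^{hC})$ vanishes above a bounded degree.
\end{enumerate}
\end{proposition}

\begin{proof}
We work in the derived $\infty$-category of $\bbF_pE$-modules, with tensor product over $\bbF_p$ and cohomological grading. Choose $a$ with $H^i(T)=0$ for $i>a$. We consider only indices with $d_\alpha-1>p^2a$, and write $Z=Z_\alpha$ and $d=d_\alpha$. Put
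$$R=C^*(Z),\qquad L=\tau^{\leq a}R,\qquad J=\text{fibre of }L\to R.$$

\emph{Step 1: operations on $L$ and $J$.} The cofibre of $L\to R$ has cohomology in degrees at least $d-1$, while $L^{\otimes m}$ has cohomology in degrees at most $ma$. Therefore
\begin{equation}\label{eq:lift}
\Map(L^{\otimes m},L)\xrightarrow{\ \simeq\ }\Map(L^{\otimes m},R)\qquad(0\leq m\leq p^2).
\end{equation}
So the $E_\infty$-structure of $R$ restricts uniquely to $L$ in arities at most $p^2$, with all its symmetries and coherences. The homotopy pullback $L\times_RL\simeq L\oplus J$ inherits this structure, with $J$ as an ideal.

The construction of the Steenrod operations on the cohomology of an $E_\infty$-algebra \cite{may}, their instability, and their compatibility with connecting maps use only arity $p$. The Cartan formula uses arity $2p\leq p^2$, and the Adem relations use arity $p^2$. Hence, for $C\leq E$, the algebra $A_C=H^*(L^{hC})$ and its module $M_C=H^*(J^{hC})$ carry operations $P^i$ and $\beta P^i$, $i\in\bbZ$, with these properties. (For $p=2$, read $Sq^i$ for $P^i$.) The $A_C$-linear exact sequence
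\begin{equation}\label{eq:gysin}
\dots\to M_C\to A_C\to H^*_C(Z)\xrightarrow{\ +1\ }M_C\to\cdots
\end{equation}
respects the operations, and is natural for restriction to subgroups.

\emph{Step 2: identifying $A_C$.} The complex $C^*(T)$, its tensor square, and its $p$-th extended power are each represented by a bounded above complex of finitely generated free $\bbF_pE$-modules. Homotopy classes of maps out of such a complex commute with filtered colimits of complexes concentrated in nonnegative degrees. So for some $N$ there is a homotopy section $C^*(T)\to C^*(T_N)$. After increasing $N$, it commutes up to homotopy with the unit, the product, and the structure map on the $p$-th extended power.

For almost all $\alpha$, composing with $C^*(T_N)\to R$ gives a map which lifts to an equivalence $C^*(T)\simeq L$. By \eqref{eq:lift} the lift has the same compatibilities. Thus $A_C\cong H^*_C(T)$ as algebras with operations, and $A_C$ is an unstable algebra. By (F3),
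$$B_C:=\Fix_CA_C\cong H^*(T^{hC}).$$
The map $A_C\to H^*_C(Z)$ factors through a section $A_C\to H^*_C(T_N)$ of unstable algebras. Hence the induced map $B_C\to H^*(Z^{hC})$ is the one coming from the fact that $(Z_\alpha^{hC})$ lies over $T^{hC}$.

\emph{Step 3: the Thom module.} By hypothesis, $H^*(J)$ is free over $H^*(L)$ on a class of degree $d$. The group $E$ acts trivially on the line $H^d(J)$, and $J$ has no lower cohomology. So this class lifts uniquely to a class $U\in M_C$, compatibly with restriction. Multiplication by $U$ is an equivalence $L[-d]\to J$. Therefore $M_C$ is free over $A_C$ on $U$.

For $i<0$ we have $P^iU=0$ for degree reasons. Also $P^0U=U$. Indeed, this can be checked on the trivial subgroup, where $U$ is the coboundary of a class in $H^*(Z)$. By the Cartan formula, $P^0$ is the identity on $M_C$. The algebra of generalized operations modulo $P^0=1$ is the Steenrod algebra \cite[Theorem 1.4]{mandell}. So $M_C$ is an unstable $A_C$-module in the usual sense.

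\emph{Step 4: applying $\Fix$.} The connected algebra $B_C$ has a unique augmentation. Its adjoint is a map $A_C\to H^*C$ of unstable algebras, induced by any compatible choice of components of the spaces $T_N^{hC}$. These maps therefore commute with restriction. Put
$$\overline M_C=M_C\otimes_{A_C}H^*C=H^*C\cdot\overline U.$$
By (F2), $\Fix_C\overline M_C$ is one dimensional. Let $\iota$ be a generator, and let $j_C\geq0$ be its degree. By (F1),
$$\Fix_CM_C\otimes_{B_C}\bbF_p\cong\Fix_C\overline M_C,$$
so $\Fix_CM_C$ is generated over $B_C$ by one element of degree $j_C$. Since $M_C$ is a shift of $A_C$ as an $H^*C$-module, (F2) gives $\dim\Fix_CM_C=\dim B_C$. Hence $\Fix_CM_C$ is free over $B_C$ on this element.

Now apply $\Fix_C$ to \eqref{eq:gysin}. The finite dimensional algebra $B_C$ does not depend on $\alpha$. If $j_C\to\infty$, then $\Fix_CM_C\to B_C$ is zero for almost all $\alpha$, and $(Z_\alpha^{hC})$ is spherical of dimension $(j_C)$. If $j_C$ is bounded, then $H^*(Z_\alpha^{hC})$ vanishes above a bounded degree.

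\emph{Step 5: the representation.} It remains to find $W$ with $\dim W^C=j_C$ for all $C$. The unit sends $\overline U$ to $e_C\otimes\iota$, where $e_C\in H^{d-j_C}(C)$ becomes invertible when the linear forms are inverted. So, in the polynomial ring $H^*C/\sqrt0$, the class $e_C$ is a scalar times a product of nonzero linear forms $\lambda_1\cdots\lambda_t$.

Let $P=\sum_iP^i$, and write $P(\overline U)=w_C\overline U$. Then $P(e_C)=w_Ce_C$, so
$$w_C=\prod_{i=1}^t(1+\lambda_i^{p-1})\quad\text{in } H^*C/\sqrt0.$$
Its top degree is $(p-1)(d-j_C)$. On the other hand, $w_C$ is the restriction of $w_E$. Thus $d-j_C$ is the total degree of the linear factors of $e_E$ that do not vanish on $C$. Let $W$ be the sum of the trivial representation $\bbR^{j_E}$ and, for each linear factor of $e_E$, an irreducible real representation with the corresponding kernel. Then $\dim W^C=j_C$.
\end{proof}

\subsection{Construction of a character}
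Proposition \ref{prop:key} can be applied again to the fixed point towers that it produces. This is how nonabelian subgroups enter.

\begin{proposition}\label{prop:character}
Let $(Z_\alpha)$ be a spherical sequence of $G$-towers over $T$. Let $\cF$ be a family of $p$-subgroups such that $T^{hQ}$ is connected for all $Q\in\cF$. Then there is an $\cF$-character $\chi$ such that, for almost all $\alpha$, the tower $Z_\alpha^{hQ}$ is connected for all $Q\in\cF^\chi$.
\end{proposition}

\begin{proof}
Call $Q\in\cF$ \emph{spherical} if $(Z_\alpha^{hQ})$ is spherical over $T^{hQ}$, and in that case let $(d_\alpha(Q))$ be its dimension. Call $Q$ \emph{good} if all its subgroups are spherical. The trivial group is good.

We claim that a spherical group $Q$ with a good maximal subgroup $K$ is good. Use induction on $|Q|$, and let $K'\neq K$ be another maximal subgroup. The group $K_0=K\cap K'$ is good and $Q/K_0\cong(\bbZ/p)^2$. Apply Proposition \ref{prop:key} to the $Q/K_0$-towers $Z_\alpha^{hK_0}$. Since $Q$ is spherical, $\dim W_\alpha^{Q/K_0}\to\infty$. So $\dim W_\alpha^{K'/K_0}\to\infty$, and $K'$ is spherical. By induction $K'$ is good. This proves the claim.

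Define
$$\delta(Q)=\lim_\alpha \frac{d_\alpha(Q)}{d_\alpha(1)}$$
if $Q$ is good, and $\delta(Q)=0$ for the other $Q\in\cF$. This function is invariant under conjugation in $G$, and $\delta(1)=1$. Let $K\trianglelefteq P\in\cF$ with $P/K$ elementary abelian. If $K$ is good, Proposition \ref{prop:key} and the claim give representations $W_\alpha$ of $P/K$ with
$$\delta(Q)=\lim_\alpha\frac{\dim W_\alpha^{Q/K}}{d_\alpha(1)}\qquad(K\leq Q\leq P).$$
If $K$ is not good, then $\delta$ vanishes on all these $Q$. It follows that $\delta$ takes values in $[0,1]$, is nonincreasing under inclusion, and satisfies Borel's formula
\begin{equation}\label{eq:borel}
\delta(K)-\delta(P)=\sum_{K<Q<P}\big(\delta(Q)-\delta(P)\big)\qquad\text{if }P/K\cong(\bbZ/p)^2.
\end{equation}

All these conditions, together with vanishing outside the good subgroups, are rational linear equations and inequalities. So they also have a rational solution. Let $n$ be a positive multiple of it with values in $4\bbZ$. The theorem of Dotzel and Hamrick (\cite{dh}, \cite[Section III.5]{td}) implies that a nonnegative, nonincreasing, conjugation invariant function on the subgroups of a $p$-group, with values in $4\bbZ$ and satisfying \eqref{eq:borel}, is the dimension function of a real representation. Thus each $P\in\cF$ has a real representation $V_P$ with $\dim V_P^Q=n(Q)$ for $Q\leq P$.

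Let $\chi_P$ be the average of the Galois conjugates of the character of $V_P$. It is rational valued, constant on the generators of each cyclic subgroup, and $\sum_{g\in Q}\chi_P(g)=|Q|\,n(Q)$. So $\chi_P(g)$ is determined by the values of $n$ on the subgroups of $\langle g\rangle$. The functions $\chi_P$ are therefore restrictions of a single class function $\chi$ on $G$. This is an $\cF$-character, and every member of $\cF^\chi$ is good. The conclusion follows.
\end{proof}

\subsection{Passing to the limit}
For a simply connected space $X$ of finite type, let $\widehat X_N$ be the $N$-th Postnikov section of the $N$-th stage of the Bousfield--Kan $\bbF_p$-tower of $X$. This is a functorial tower of $p$-finite spaces, and $H^*(\widehat X)=H^*(X)$. For $n>N+1$, the projection $X\times\bbS^n\to X$ induces an equivalence on the levels up to $N$ \cite[I.6 and III.6]{bk}. If $G$ acts on $X$, then $\widehat X$ is a $G$-tower, and comparing Serre spectral sequences gives $H^*_Q(\widehat X)=H^*_Q(X)$.

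\begin{proof}[Proof of Theorem \ref{thm:main}, $(3)\Rightarrow(1)$]
Consider sequences $\bn=(n_1,\dots,n_j)$ with $2\leq n_1<\dots<n_j$ and $0\leq j\leq k$. A \emph{tower of type $\bn$} is a $G$-tower whose underlying tower is identified with that of $\bbS^{n_1}\times\dots\times\bbS^{n_j}$. Its truncation at level $N$ determines a pointed homotopy class of maps from $BG$ to the classifying space of the self-equivalences of a fixed finite diagram of $p$-finite spaces. That classifying space has finitely many nonzero homotopy groups, all finite. So there are only finitely many such classes. For $n>N+1$, the truncations of towers of types $(\bn,n)$ and $\bn$ are classified by the same finite set.

Define \emph{admissible} towers by descending induction on $j$. For $j=k$, they are the towers $\widehat X$ of finite dimensional free $G$-complexes $X\simeq\bbS^{n_1}\times\dots\times\bbS^{n_k}$. For $j<k$, a tower $T$ of type $\bn$ is admissible if there are admissible towers $Z_\alpha$ of types $(\bn,m_\alpha)$, with $m_\alpha\to\infty$, such that $Z_\alpha$ and $T$ have the same truncation at a level $N_\alpha\to\infty$. In this case $(Z_\alpha)$ is spherical over $T$, of dimension $(m_\alpha+1)$. Call $\bn$ admissible if there is an admissible tower of that type.

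If $(\bn,n)$ is admissible for infinitely many $n$, then so is $\bn$. Indeed, by finiteness and a diagonal argument, we can choose a sequence of the corresponding towers whose truncations at each level are eventually constant. These limiting truncations are compatible and assemble into a tower of type $\bn$.

Suppose that the empty sequence is not admissible. For each inadmissible $\bn$ of length less than $k$, choose $\phi(\bn)$ such that $(\bn,n)$ is inadmissible for all $n>\phi(\bn)$. There are finitely many sequences with a given last entry $m$, where the empty sequence counts as having last entry $0$. Choose $\Phi(m)>m+1$ larger than all their values of $\phi$. Then every $\Phi$-spaced sequence of length $k$ is inadmissible, contradicting (3).

So there is an admissible tower $T^0$ of empty type. It is contractible, so $(T^0)^{hQ}$ is connected for every $Q$ in the family $\cF_0$ of all $p$-subgroups. Suppose that $j<k$ and that we have an admissible tower $T^j$, of a type of length $j$, such that $(T^j)^{hQ}$ is connected for all $Q\in\cF_j$. Apply Proposition \ref{prop:character} to a sequence $(Z_\alpha)$ showing that $T^j$ is admissible. We get an $\cF_j$-character $\chi_{j+1}$ and an admissible tower $T^{j+1}=Z_\alpha$ with the same property for $\cF_{j+1}=\cF_j^{\chi_{j+1}}$.

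After $k$ steps we reach $T^k=\widehat X$, with $X$ free and finite dimensional. If $C$ has order $p$, then $H^*_C(X)=H^*(X/C)$ is finite dimensional. So $H^*(\widehat X^{hC})=0$ by (F2) and (F3), and $C\notin\cF_k$. Hence $\cF_k=\{1\}$ and $\ell_p(G)\leq k$. This holds for every prime $p$.
\end{proof}

The implication (2)$\Rightarrow$(3) is trivial, so Theorem \ref{thm:main} is proved. Theorem \ref{thm:smooth} follows from it and Proposition \ref{prop:smooth}, since smooth $G$-manifolds have equivariant triangulations.

\section{Free actions of linear groups}\label{sec:linear}

We first record some general bounds. The class function used in part (3) is that of Klaus \cite[Section 4]{klaus}.

\begin{lemma}\label{lem:bounds}
Let $S$ be a Sylow $p$-subgroup of $G$.
\begin{enumerate}
\item If $E\in\cF$ is elementary abelian and nontrivial, and $\chi$ is an $\cF$-character, then $\cF^\chi$ contains a subgroup of index $p$ in $E$. Hence $\ell_p(G)\geq\rk_p(G)$.
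\item $\ell_p(G)\leq\log_p|S|$.
\item If the elements of order $p$ in $S$ commute, then $\ell_p(G)=\rk_p(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The kernel of an irreducible constituent of $\chi|_E$ has index at most $p$.

(2) Suppose that all members of $\cF$ have order at most $p^t$, with $t\geq 1$. Put $\chi(1)=p^t-1$ and $\chi(g)=-1$ for $g\neq1$. On $P\in\cF$, this is $p^t/|P|$ times the regular character, minus the trivial character. So the members of $\cF^\chi$ have order less than $p^t$.

(3) Suppose that all members of $\cF$ have rank at most $t\geq1$. Put $\chi(1)=p^t-1$, $\chi(g)=-1$ if $g$ has order $p$, and $\chi(g)=0$ otherwise. On $P\in\cF$, this is proportional to the character induced from the character in (2) on the elementary abelian normal subgroup $\{g\in P\mid g^p=1\}$. So the members of $\cF^\chi$ have rank less than $t$.
\end{proof}

For $\GL_3$ in odd characteristic, the crude bound (2) is attained. The case $s=1$ below is essentially the obstruction found by \"Unl\"u \cite{unlu}; see also \cite{jackson}.

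\begin{proposition}\label{prop:GL3}
If $p$ is odd and $q=p^s$, then $\ell_p(\GL_3(q))=3s$.
\end{proposition}

\begin{proof}
The upper unitriangular matrices form a Sylow $p$-subgroup $S$ of order $q^3$, so $\ell_p\leq3s$. Let $x$ and $y$ denote the two entries just above the diagonal. A nonidentity element of $S$ is a transvection if $xy=0$, and is regular unipotent otherwise. Each kind forms one conjugacy class of $\GL_3(q)$.

For an additive subgroup $D\leq\bbF_q^2$, let $S_D$ be the subgroup of $S$ defined by $(x,y)\in D$. Fix a flag $0=A_0<A_1<\dots<A_s=\bbF_q$ of $\bbF_p$-subspaces. For $0\leq b\leq a\leq s$, put
$$D(a,b)=A_a\times A_b,\qquad D'(a,b)=\{(x,y)\in A_a\times A_a\mid x-y\in A_b\}.$$
Both have order $p^{a+b}$, and $D(a,a)=D'(a,a)$. Call a subgroup of $S$ \emph{standard} if it is elementary abelian or is $S_D$ for one of these $D$. The group $S$ is standard. It suffices to prove the following: \emph{if $\cF$ contains a standard subgroup $P\neq1$ and $\chi$ is an $\cF$-character, then $\cF^\chi$ contains a standard subgroup of index $p$ in $P$.}

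For elementary abelian $P$ this is Lemma \ref{lem:bounds}(1). Since $p$ is odd, this covers the case $b=0$. So let $P=S_{D(a,b)}$ or $P=S_{D'(a,b)}$, with $b\geq1$. Counting the two classes gives constants $\lambda,\mu,\nu$ such that
$$f(D):=\frac1q\sum_{g\in S_D}\chi(g)=\lambda+\mu\big(|D_1|+|D_2|\big)+\nu|D|,$$
where $D_1$ and $D_2$ are the intersections of $D$ with the coordinate axes. In particular,
\begin{align*}
f(D(a,b))&=\lambda+\mu(p^a+p^b)+\nu p^{a+b},\\
f(D'(a,b))&=\lambda+2\mu p^b+\nu p^{a+b}.
\end{align*}
If $S_D\in\cF$, then $f(D)\geq0$, and $f(D)>0$ exactly when $S_D\in\cF^\chi$.

We first show that $f(0)>0$. Let $\tau$ be the value of $\chi$ on transvections. If $f(0)=0$, then $\chi(1)+(q-1)\tau=0$, so $\tau<0$. Then $f(D(1,0))=(p-1)\tau<0$. This is impossible, as $S_{D(1,0)}\leq P$.

\emph{Case 1: $P=S_{D(a,b)}$.} If $f(D(a,b-1))>0$, we are done. Otherwise $f$ vanishes on both $D(a,b-1)$ and $D(a,b)$. This forces $\mu=-\nu p^a$ and $\lambda=\nu p^{2a}$. Then $f(0)=\nu(p^a-1)^2$, so $\nu>0$. If $b<a$, then
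$$f(D(a-1,b))=\nu(p^a-p^{a-1})(p^a-p^b)>0.$$
If $b=a$, then $f(D'(a,a-1))=\nu(p^{2a}-p^{2a-1})>0$.

\emph{Case 2: $P=S_{D'(a,b)}$ with $b<a$.} If $f(D'(a,b-1))>0$, we are done. Otherwise $f$ vanishes on both $D'(a,b-1)$ and $D'(a,b)$. This forces $\lambda=0$ and $2\mu=-\nu p^a$. Then $f(0)=\nu(1-p^a)$, so $\nu<0$, and
$$f(D'(a-1,b))=\nu p^b(p^{a-1}-p^a)>0.$$
In each case we have found the required subgroup.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GL3}]
Let $G=\GL_3(q)$ with $q=p^s$. Two elements of $S$ commute exactly when their images in $\bbF_q^2$ are linearly dependent over $\bbF_q$. So abelian subgroups of $S$ have order at most $q^2$, and $S_{D(s,0)}$ shows that $\rk_p(G)=2s$.

Let $r\neq p$ be a prime. The Brauer character of the natural module restricts on each $r$-subgroup to the character of a faithful three dimensional complex representation. Let $\theta$ be the average of its Galois conjugates, extended by zero to $G$. Then $\theta,\ \theta-1,\ \theta-2$ is a reduction sequence at $r$: its $i$-th family consists of the $r$-subgroups whose fixed subspace has dimension at least $i$. Thus $\rk_r(G)\leq\ell_r(G)\leq3$.

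Since $s\geq2$, we get $\rk(G)=2s$, $\ell(G)=3s$ and $\ell_2(G)<3s$. Theorem \ref{thm:smooth} gives the smooth action. For each $k<3s$, Theorem \ref{thm:main} gives a function excluding free actions on $k$ spheres, and we take $\Phi$ to be their maximum.
\end{proof}

\begin{thebibliography}{99}

\bibitem{as} A.~Adem and J.~H.~Smith, \emph{Periodic complexes and group actions}, Ann. of Math. (2) \textbf{154} (2001), 407--435.

\bibitem{bc} D.~J.~Benson and J.~F.~Carlson, \emph{Complexity and multiple complexes}, Math. Z. \textbf{195} (1987), 221--238.

\bibitem{bk} A.~K.~Bousfield and D.~M.~Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem{cp} F.~X.~Connolly and S.~Prassidis, \emph{Groups which act freely on $\bbR^m\times S^{n-1}$}, Topology \textbf{28} (1989), 133--148.

\bibitem{davis} J.~F.~Davis, \emph{Any finite group acts freely and homologically trivially on a product of spheres}, arXiv:1209.0370.

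\bibitem{td} T.~tom Dieck, \emph{Transformation groups}, de Gruyter, 1987.

\bibitem{dh} R.~M.~Dotzel and G.~C.~Hamrick, \emph{$p$-group actions on homology spheres}, Invent. Math. \textbf{62} (1981), 437--442.

\bibitem{dress} A.~W.~M.~Dress, \emph{Induction and structure theorems for orthogonal representations of finite groups}, Ann. of Math. (2) \textbf{102} (1975), 291--325.

\bibitem{dw} W.~G.~Dwyer and C.~W.~Wilkerson, \emph{Smith theory and the functor $T$}, Comment. Math. Helv. \textbf{66} (1991), 1--17.

\bibitem{gs} J.~Grodal and J.~H.~Smith, \emph{Classification of homotopy $G$-actions on spheres}, extended abstract, Oberwolfach Reports.

\bibitem{ilhan} A.~G\"u\c cl\"ukan \.Ilhan, \emph{Obstructions for constructing equivariant fibrations}, arXiv:1110.3880.

\bibitem{hy} I.~Hambleton and E.~Yal\c c\i n, \emph{Group actions on spheres with rank one prime power isotropy}, arXiv:1503.06298.

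\bibitem{survey} I.~Hambleton and E.~Yal\c c\i n, \emph{Equivariant CW-complexes homotopy equivalent to spheres: a survey}, arXiv:2605.02760.

\bibitem{hanke} B.~Hanke, \emph{The stable free rank of symmetry of products of spheres}, Invent. Math. \textbf{178} (2009), 265--298.

\bibitem{jackson} M.~A.~Jackson, \emph{$\mathrm{Qd}(p)$-free rank two finite groups act freely on a homotopy product of two spheres}, J. Pure Appl. Algebra \textbf{208} (2007), 821--831.

\bibitem{klaus} M.~Klaus, \emph{Constructing free actions of $p$-groups on products of spheres}, Algebr. Geom. Topol. \textbf{11} (2011); arXiv:1011.1274.

\bibitem{lannes} J.~Lannes, \emph{Sur les espaces fonctionnels dont la source est le classifiant d'un $p$-groupe ab\'elien \'el\'ementaire}, Publ. Math. IH\'ES \textbf{75} (1992), 135--244.

\bibitem{lz} J.~Lannes and S.~Zarati, \emph{Th\'eorie de Smith alg\'ebrique et classification des $H^*V$-$\mathcal U$-injectifs}, Bull. Soc. Math. France \textbf{123} (1995), 189--223.

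\bibitem{ln} I.~J.~Leary and B.~E.~A.~Nucinkis, \emph{On groups acting on contractible spaces with stabilizers of prime power order}, arXiv:0903.1189.

\bibitem{libman} A.~Libman, \emph{On the homotopy groups of the self equivalences of linear spheres}, arXiv:1301.2511.

\bibitem{mtw} I.~Madsen, C.~B.~Thomas and C.~T.~C.~Wall, \emph{The topological spherical space form problem II}, Topology \textbf{15} (1976), 375--382.

\bibitem{mandell} M.~A.~Mandell, \emph{$E_\infty$ algebras and $p$-adic homotopy theory}, Topology \textbf{40} (2001), 43--94.

\bibitem{may} J.~P.~May, \emph{A general algebraic approach to Steenrod operations}, Lecture Notes in Math. 168, Springer, 1970, 153--231.

\bibitem{milnor} J.~Milnor, \emph{Groups which act on $S^n$ without fixed points}, Amer. J. Math. \textbf{79} (1957), 623--630.

\bibitem{morel} F.~Morel, \emph{Ensembles profinis simpliciaux et interpr\'etation g\'eom\'etrique du foncteur $T$}, Bull. Soc. Math. France \textbf{124} (1996), 347--373.

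\bibitem{oy} C.~Okay and E.~Yal\c c\i n, \emph{Dimension functions for spherical fibrations}, arXiv:1710.07315.

\bibitem{swan} R.~G.~Swan, \emph{Periodic resolutions for finite groups}, Ann. of Math. (2) \textbf{72} (1960), 267--291.

\bibitem{unlu} \"O.~\"Unl\"u, \emph{Constructions of free group actions on products of spheres}, Ph.D. thesis, University of Wisconsin, 2004.

\bibitem{uy} \"O.~\"Unl\"u and E.~Yal\c c\i n, \emph{Fusion systems and group actions with abelian isotropy subgroups}, arXiv:1104.2696.

\bibitem{uy2} \"O.~\"Unl\"u and E.~Yal\c c\i n, \emph{Constructing homologically trivial actions on products of spheres}, arXiv:1203.5882.

\bibitem{vdb} K.~VandeBogert, \emph{Carlsson's conjecture and the generalized total rank conjecture in characteristic two}, arXiv:2607.22844.

\bibitem{wall} C.~T.~C.~Wall, \emph{Surgery on compact manifolds}, 2nd ed., Amer. Math. Soc., 1999.

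\bibitem{wall6} C.~T.~C.~Wall, \emph{Classification of Hermitian forms VI. Group rings}, Ann. of Math. (2) \textbf{103} (1976), 1--80.

\end{thebibliography}

\end{document}
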